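\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\CC{\mathbb C}
\def\NN{\mathbb N}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbf T}

\begin{document}

\title{On gluing tight contact structures along tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gluing theorem along tori which does not require universal tightness: if the pieces stay tight when infinitely rotating ends are attached, then their union is tight. The completed pieces are invariants of the glued contact structure, and they determine it up to Lutz twists. It follows that the tight contact structures of finite Giroux torsion on a closed irreducible $3$-manifold form finitely many complete families of Lutz twists. On a union of two hyperbolic knot manifolds, the number of tight structures with given large torsion is a product of two numbers, and does not depend on the gluing map. The proofs combine convex surface theory with the Gram determinant of annular Temperley--Lieb diagrams.
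\end{abstract}

\maketitle

\section{Introduction}
Tightness is usually established either by a non-vanishing Heegaard Floer invariant or by a gluing theorem. In the presence of a torus, the first method follows the invariant while toric layers are attached. This is how Etnyre, Vela-Vick and Zarev \cite{EVVZ} build their limit invariants, and how Matkovi\v{c} \cite{M} compares them with the invariants of contact surgeries. It stops working once the layer makes a full turn \cite{GHV}, even with twisted coefficients when the torus separates \cite{GH}.

The second method has a different limitation. Gluing along spheres always preserves tightness \cite{C1}, but Colin's theorem for tori \cite{C2} (see also \cite{HKM}) needs universally tight pieces, and it is false for pieces which are merely tight. We show that one can dispense with covering spaces altogether. It suffices that each piece, on its own, withstands Giroux torsion along its boundary.

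For a function $h$ with $h'>0$, consider the contact structure
\[\zeta_h=\ker\big(\cos h(z)\,dx-\sin h(z)\,dy\big)\]
on $T^2$ times an interval, and write $\zeta$ for $\zeta_h$ with $h(z)=z$. A \emph{layer of length $k$} is an embedded copy of $(T^2\times[0,2\pi k],\zeta)$, and the \emph{Giroux torsion} is the supremum of the integer lengths of layers. A torus is \emph{pre-Lagrangian} if it has a neighborhood of the form $\zeta_h$.

Let $\TT=T_1\cup\dots\cup T_r$ be disjoint pre-Lagrangian tori in the interior of a compact contact $3$-manifold $(Y,\xi)$. For $k\in\NN^r$, the \emph{Lutz twist} $\xi[k]$ is obtained by inserting a layer of length $k_i$ along $T_i$. The \emph{completion} $(\widehat Y,\widehat\xi)$ is obtained by cutting along $\TT$ and continuing the rotation indefinitely on each of the $2r$ new boundary tori. We call $\xi$ \emph{stable along $\TT$} if $\widehat\xi$ is tight. This is a condition on the individual pieces, and it does not involve the gluing maps.

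\begin{thm}\label{thm:glue}
If $\xi$ is stable along $\TT$, then $\xi$ is tight, and so is $\xi[k]$ for every $k\in\NN^r$. Otherwise, $\xi[k]$ is overtwisted as soon as all $k_i$ are large.
\end{thm}

\begin{example}
Universally tight pieces with incompressible pre-Lagrangian boundary are stable, by Colin's theorem. So is every Legendrian surgery on a link in the interior of $(T^2\times[0,2\pi],\zeta)$. Indeed, each compact part of its completion embeds in a Legendrian surgery on a weakly fillable $3$-torus \cite{G2,EH}. Such a piece can be virtually overtwisted: surgery on a closed leaf, stabilized once with each sign, gives a cable space whose singular fiber has a $\pi_1$-injective, virtually overtwisted neighborhood \cite{H1}.

By Theorem \ref{thm:glue}, every manifold assembled from these pieces is tight, for arbitrary gluing maps and arbitrary interpolating layers $\zeta_h$.
\end{example}

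\begin{example}
The exterior of a transverse knot is stable exactly when the complement of the knot stays tight after any number of full Lutz twists along it. Hence, any two such non-loose knots can be spliced to a tight manifold, by any gluing map.
\end{example}

\begin{remark}
Tightness of the pieces is not enough, even for an incompressible torus. A virtually overtwisted, minimally twisting $T^2\times I$ with a pre-Lagrangian boundary component becomes overtwisted when a layer of length one is attached there \cite{H1}.
\end{remark}

The decomposition is also unique. The completion has a well-defined class $D(\xi)$, which is its isotopy class up to moving full turns from one side of a torus to the other (see Section \ref{Sec2}). When $\TT$ separates, $D(\xi)$ is a tuple of structures on the completed pieces. The group $\ZZ^r$ acts on these classes by adding turns.

\begin{thm}\label{thm:unique}
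Let $\TT$ be pre-Lagrangian for both $\xi$ and $\xi'$, and let $\xi$ be stable along $\TT$. The following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $D(\xi)=D(\xi')$;
\item $\xi[k]$ and $\xi'[k]$ are isotopic for some $k\in\NN^r$;
\item $\xi[k]$ and $\xi'[k]$ are isotopic whenever all $k_i$ are large.
\end{enumerate}
Moreover, every tight class on $\widehat Y$ is, up to adding turns, of the form $D(\xi)$.
\end{thm}

In other words, in the direct limit under Lutz twists, the stable structures on $Y$ are classified by the completed pieces. This is a toroidal counterpart of Colin's theorem on connected sums \cite{C1}.

\begin{cor}
For a single pre-Lagrangian torus, exactly one of the following holds: $\xi[k]$ is overtwisted for all large $k$; all $\xi[k]$ are tight and pairwise non-isotopic; or all $\xi[k]$ are tight and their isotopy classes are eventually periodic, so that the Giroux torsion is eventually infinite.
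\end{cor}
\proof
By Theorem \ref{thm:glue}, we may assume that $\xi$ is stable. If $\xi[k]$ is isotopic to $\xi[k+p]$ for some $k$ and some $p>0$, apply Theorem \ref{thm:unique} to $\xi$ and $\xi[p]$.
\endproof

Colin, Giroux and Honda \cite{CGH} proved that all tight structures on a closed manifold arise from finitely many by Lutz modifications. Their theorem does not say which of the modifications are tight, or which are distinct. Theorems \ref{thm:glue} and \ref{thm:unique} let us turn this upper bound into an exact description.

\begin{thm}\label{thm:families}
On a closed irreducible $3$-manifold there are finitely many contact structures $\eta_j$, each with a (possibly empty) union of disjoint pre-Lagrangian tori, such that all the Lutz twists $\eta_j[k]$ are tight, and every tight contact structure of finite Giroux torsion is contactomorphic to one of them.
\end{thm}

A \emph{hyperbolic knot manifold} is a compact $3$-manifold whose boundary is a torus and whose interior has a complete hyperbolic metric of finite volume.

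\begin{thm}\label{thm:count}
To every oriented hyperbolic knot manifold $M$ is associated an integer $N(M)\geq0$ with the following property. Let $Y=M_1\cup M_2$ be obtained by any gluing of two such manifolds. Then for all large integers $n$, there are exactly
\[N(M_1)\cdot N(M_2)\]
isotopy classes of tight contact structures on $Y$ with Giroux torsion $n$.
\end{thm}

\begin{remark}
Theorems \ref{thm:glue} and \ref{thm:unique} make no finiteness assumption, but Theorems \ref{thm:families} and \ref{thm:count} say nothing about structures of infinite torsion. We also do not reduce stability to a finite check.
\end{remark}

The proofs move the torus through a sequence of convex tori, as in Colin's isotopy discretization and Honda's state traversal \cite{C1,H2}. Testing a piece by attaching layers to it goes back to Honda's templates (see the erratum to \cite{H1}). The difficulty is that the torus may acquire many dividing curves, and that tightness of the completion does not obviously propagate from one position to the next. We propagate a number instead. All possible rotating ends are attached on both sides, and the results are summed against the inverse of a pairing between the ends, in the manner familiar from topological quantum field theory \cite{BHMV}. The key point is that this pairing is perfect: its matrix is a Gram matrix whose determinant was computed by Martin and Saleur \cite{MS} and by Chen and Przytycki \cite{CP}.

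\subsubsection*{Overview} Section \ref{Sec2} fixes the notation for completions and states the results we quote; we assume familiarity with convex surfaces \cite{G1,H1}. In Section \ref{Sec3} we construct the invariant and prove the four theorems in the order in which they are stated.

\section{Preliminaries}\label{Sec2}
\subsection{Completions}

\subsubsection*{Convention} Manifolds are oriented, and contact structures are positive and cooriented. Isotopies have compact support in the interior, and all structures on $Y$ have the same germ along $\partial Y$. We write $T^2=\RR^2/\ZZ^2$.

\subsubsection*{The manifold $\widehat Y$} Fix disjoint neighborhoods $T^2\times[-1,1]$ of the tori $T_i=T^2\times\{0\}$, and let $Y_0$ be the complement of their interiors. We form $\widehat Y$ from $Y_0$ by attaching, for each $i$, an \emph{upper cylinder} $T^2\times[-1,\infty)$ along $T^2\times\{-1\}$, and a \emph{lower cylinder} $T^2\times(-\infty,1]$ along $T^2\times\{1\}$.

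Let $\mathcal C(\widehat Y)$ be the set of isotopy classes of contact structures on $\widehat Y$ which equal $\zeta$ far out on every cylinder. The \emph{shifts} $\sigma_i^+$ and $\sigma_i^-$ insert one full turn in the $i^\text{th}$ upper and lower cylinder, respectively. That is, they push the structure forward by a diffeomorphism of the cylinder which only changes $z$, is the identity near $Y_0$, and is the translation by $2\pi$ towards $Y_0$ near infinity. They define an action of $\ZZ^{2r}$ on $\mathcal C(\widehat Y)$ which preserves tightness.

\subsubsection*{The class $D$} We call $\xi$ \emph{adapted} if it has the form $\zeta_h$ on each of the fixed neighborhoods. A linear change of the coordinates $(x,y)$ turns $\zeta_h$ into another structure of this form. So every structure for which $\TT$ is pre-Lagrangian becomes adapted after an isotopy, and in Theorem \ref{thm:unique} we take $\xi$ and $\xi'$ to be adapted.

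Extend each $h$ to $\RR$, with $h'>0$ and $h(z)=z$ for large $|z|$. The completion $\widehat\xi\in\mathcal C(\widehat Y)$ equals $\xi$ on $Y_0$, and $\zeta_h$ on the two corresponding cylinders. Replacing $h$ by $h+2\pi$ on $[-1,1]$ changes it by $(\sigma_i^+)^{-1}\sigma_i^-$. We therefore let $D(\xi)$ be the class of $\widehat\xi$ modulo the kernel of
\[s:\ZZ^{2r}\rightarrow\ZZ^r,\qquad s(\sigma_i^\pm)=e_i .\]
The quotient group $\ZZ^r$ acts on such classes. Writing $\sigma^k$ for this action, we have
\[D(\xi[k])=\sigma^kD(\xi).\]

\subsection{Contact structures on thickened tori}\label{ss:tori}

\subsubsection*{Invariant structures} The \emph{dividing set} of an $S^1$-invariant contact structure on $\Sigma\times S^1$ is the multicurve in $\Sigma$ over which the orbits are Legendrian. It separates $\Sigma$ into positive and negative regions. By Lutz \cite{L} (see also \cite[Section 4]{G3}), every such signed multicurve is realized, compatibly with given boundary germs. Furthermore, two invariant structures which agree outside a compact subset of the interior are isotopic if their signed dividing sets are isotopic.

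Sections over $\Sigma$ are convex, with this same dividing set. Thus, Giroux's criterion gives the following.
\begin{enumerate}[label=(OT)]
\item If there is a section with Legendrian boundary over an annulus, and the dividing set has a contractible circle in that annulus, then the structure is overtwisted.
\end{enumerate}

\subsubsection*{Classification} We use two consequences of Honda's classification \cite[Theorem 2.2 and Section 5]{H1}. Let $T^2\times I$ be tight with convex boundary.
\begin{enumerate}[label=(H\arabic*)]
\item Suppose that the twisting is positive, that all dividing curves on the boundary are parallel to the orbits of a linear $S^1$-action, and that the boundary tori are invariant and in standard form. Then the structure is isotopic, relative to the boundary, to an invariant one.
\item If each boundary torus has two dividing curves and the twisting exceeds $\pi$, then the structure is a $\zeta_h$ with perturbed boundary.
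\end{enumerate}
For (H1), one factors the thickened torus into nonrotative outer layers and a rotative layer with two dividing curves on each side. All of Honda's models for these layers are invariant. Only the existence of the factorization is needed; its uniqueness is the subject of the erratum.

On $T^2\times\RR$, write $\sigma^m\zeta$ for $\zeta_h$ with $h(z)=z$ near $-\infty$ and $h(z)=z+2\pi m$ near $+\infty$. These structures are pairwise non-isotopic, since they close up to distinct structures on $T^3$ \cite{G2,K}.

\subsection{Annular diagrams}
An \emph{$n$-diagram} is an isotopy class of $n$ disjoint arcs in $S^1\times[0,\infty)$ which join $2n$ given points of $S^1\times\{0\}$ in pairs. There are $\binom{2n}{n}$ of them. Given diagrams $d$ and $e$, draw $d$ reflected in $S^1\times(-\infty,0]$, so that $d\cup e$ is a union of circles. Let $b(d,e)$ be the number of contractible circles, and $c(d,e)$ the number of essential ones.

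\begin{thm}[\cite{MS,CP}]\label{thm:gram}
Let $P_0=2$, $P_1=\delta$ and $P_{i+1}=\delta P_i-P_{i-1}$. Then
\[\det\big(\delta^{\,b(d,e)}\tau^{\,c(d,e)}\big)_{d,e}=\prod_{i=1}^n\big(P_i(\delta)^2-\tau^2\big)^{\binom{2n}{n-i}}.\]
\end{thm}

As $P_i(0)\in\{0,\pm2\}$, this matrix is invertible for $\delta=0$ and $|\tau|=1$.

\subsection{Finiteness}\label{ss:finite}
For Theorems \ref{thm:families} and \ref{thm:count} only, we need the relative version of the finiteness theorem of Colin, Giroux and Honda.

\begin{thm}[\cite{CGH}]\label{thm:CGH}
On a compact $3$-manifold, the tight contact structures with a given germ along the boundary and with Giroux torsion at most $n$ form finitely many classes under diffeomorphisms fixing the boundary.
\end{thm}

We also use that a closed irreducible $3$-manifold contains, up to diffeomorphism, finitely many systems of disjoint, pairwise non-parallel, incompressible tori. This is a standard consequence of the torus decomposition \cite{J}. In a tight manifold, a layer of length at least one is incompressible, since otherwise one of its closed leaves would bound a disk with twisting number zero.

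\section{Proofs}\label{Sec3}

Let $F\subset T^2\times\RR$ be the graph of a function on $T^2$, with a germ of a contact structure for which $F$ is convex. An \emph{upper end} at $F$ is a contact structure on the region above $F$ which has the given germ along $F$ and equals $\zeta$ near infinity. \emph{Lower ends} are defined in the same way on the region below $F$. We consider ends up to isotopy relative to $F$, and write $\sigma$ for the shift on either kind of end.

If $F$ has a contractible dividing curve, then all ends are overtwisted, by Giroux's criterion. Otherwise it has $2n$ parallel essential dividing curves, for some $n\geq1$.

\begin{lem}\label{lem:ends}
In the latter case there are lower ends $a_d$ and upper ends $\beta_d$, indexed by the $n$-diagrams, and integers $u_d$ and $v_d$, such that:
\begin{enumerate}
\item every tight lower end is isotopic to some $\sigma^ja_d$, and every tight upper end to some $\sigma^j\beta_d$;
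\item if $b(d,e)>0$, then $a_d\cup\beta_e$ is overtwisted;
\item if $b(d,e)=0$, then $a_d\cup\beta_e$ is isotopic to $\sigma^m\zeta$, where $2m=c(d,e)+u_d+v_e$.
\end{enumerate}
\end{lem}
\proof
By Giroux flexibility, the isotopy classes of ends and of their unions depend only on the dividing set of $F$. So we may assume that $F=T^2\times\{0\}$ is in standard form, and that its germ is invariant under the circle of translations parallel to the dividing curves. The quotient of $T^2\times\RR$ by this circle is a cylinder. The $2n$ Legendrian orbits on $F$ give $2n$ marked points on $S^1\times\{0\}$, and the dividing set of $\zeta$ consists of horizontal circles at distance $\pi$ from each other.

Choose $\beta_d$ to be an invariant upper end whose dividing set consists of the diagram $d$ followed by infinitely many essential circles. Choose $a_d$ in the same way from the reflected diagram.

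Let $\beta$ be a tight upper end. In the region where $\beta=\zeta$, take an invariant convex torus with two dividing curves, with at least a full turn of $\zeta$ below it. Applying (H1) between $F$ and this torus, we make $\beta$ invariant. By (OT), its dividing set has no contractible circles, so it consists of a diagram $d$ and essential circles. Up to compactly supported isotopy, it differs from the dividing set of $\beta_d$ by adding or deleting essential circles. Their number is even, because the signs agree both along $F$ and at infinity. By Lutz's theorem, $\beta$ is isotopic to a shift of $\beta_d$. The same applies to lower ends, which proves (1).

The union $a_d\cup\beta_e$ is invariant, and its dividing set is $d\cup e$ together with the essential circles of the two ends. So (2) follows from (OT). If $b(d,e)=0$, all the circles are essential, and by Lutz's theorem the union is isotopic to some $\sigma^m\zeta$. Here $2m$ is the excess of circles over those of $\zeta$ in a large compact cylinder. This excess is the sum of $c(d,e)$, a contribution from $a_d$, and a contribution from $\beta_e$.
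\endproof

Fix $t\in\CC$ with $|t|=1$. Let $B(F)$ be the complex vector space generated by the isotopy classes of upper ends, with the relations
\[\sigma\beta=t\beta\quad\text{for all }\beta,\qquad\beta=0\quad\text{for overtwisted }\beta.\]
Define $A(F)$ in the same way from lower ends. By Lemma \ref{lem:ends}, the union of a lower and an upper end is either overtwisted or isotopic to $\sigma^m\zeta$ for a unique $m$. Setting $\langle a,\beta\rangle=0$ in the first case and $\langle a,\beta\rangle=t^m$ in the second, we get a bilinear pairing
\[\langle\ ,\ \rangle:A(F)\times B(F)\rightarrow\CC.\]

\begin{lem}\label{lem:perfect}
The spaces $A(F)$ and $B(F)$ are finite-dimensional, and the pairing is perfect.
\end{lem}
\proof
If $F$ has a contractible dividing curve, both spaces are zero. Otherwise they are spanned by the $a_d$ and the $\beta_d$. Choose $\tau$ with $\tau^2=t$. By Lemma \ref{lem:ends},
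\[\langle a_d,\beta_e\rangle=\tau^{u_d}\cdot0^{\,b(d,e)}\tau^{\,c(d,e)}\cdot\tau^{v_e},\]
where $0^0=1$. This matrix is invertible by Theorem \ref{thm:gram}. Hence the two spanning sets are bases, and the pairing is perfect.
\endproof

We can therefore form the element
\[\omega_F=\sum_j a_j\otimes\beta^j\in A(F)\otimes B(F),\]
where $(a_j)$ is any basis of $A(F)$ and $(\beta^j)$ is the dual basis of $B(F)$. It does not depend on the basis.

\begin{prop}\label{prop:invariant}
Let $t_1,\dots,t_r$ be complex numbers of modulus one. Suppose that $f:\mathcal C(\widehat Y)\rightarrow\CC$ vanishes on overtwisted classes and satisfies $f(\sigma_i^\pm P)=t_if(P)$ for all $P$ and $i$. Then to every contact structure $\xi$ on $Y$ one can assign a number $I_f(\xi)$ such that:
\begin{enumerate}
\item $I_f(\xi)$ depends only on the isotopy class of $\xi$;
\item $I_f(\xi)=0$ if $\xi$ is overtwisted;
\item $I_f(\xi)=f(\widehat\xi)$ if $\xi$ is adapted.
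\end{enumerate}
\end{prop}
\proof
For each $i$, choose a convex torus $F_i$ which is a graph in the $i^\text{th}$ neighborhood $T^2\times(-1,1)$. A generic graph will do. Define $A(F_i)$ and $B(F_i)$ using the germ of $\xi$ and the parameter $t_i$.

A choice of ends $a_i$ and $\beta_i$ at every $F_i$ determines an element of $\mathcal C(\widehat Y)$. On $Y_0$ we use $\xi$. On the $i^\text{th}$ upper cylinder we use $\xi$ below $F_i$ and $\beta_i$ above it. On the $i^\text{th}$ lower cylinder we use $\xi$ above $F_i$ and $a_i$ below it. By the hypotheses on $f$, evaluating $f$ on this element defines a linear form on $\bigotimes_i A(F_i)\otimes B(F_i)$. Let $I_f(\xi)$ be its value on $\omega_{F_1}\otimes\dots\otimes\omega_{F_r}$.

\emph{Independence of the tori.} We change one torus at a time, and suppress the others from the notation. Any two graphs in $T^2\times(-1,1)$ lie below a third convex graph. So it suffices to compare disjoint tori $F$ and $F'$, with $F$ below $F'$. Let $N$ be the restriction of $\xi$ to the region between them. Attaching $N$ gives linear maps
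\[N_A:A(F)\rightarrow A(F'),\qquad N_B:B(F')\rightarrow B(F).\]
They are adjoint: $\langle N_Aa,\beta'\rangle=\langle a,N_B\beta'\rangle$, since both sides are computed from the structure $a\cup N\cup\beta'$.

We claim that
\begin{equation}\label{eq:omega}
(N_A\otimes1)\,\omega_F=(1\otimes N_B)\,\omega_{F'}\quad\text{in }A(F')\otimes B(F).
\end{equation}
Indeed, pair the first factor with $\beta'\in B(F')$ and the second with $a\in A(F)$. The left side gives $\langle N_Aa,\beta'\rangle$ and the right side gives $\langle a,N_B\beta'\rangle$. These agree, so \eqref{eq:omega} follows from Lemma \ref{lem:perfect}.

Now delete $N$ from $Y$, attach $\beta\in B(F)$ along $F$ and $a'\in A(F')$ along $F'$, and evaluate $f$. This defines a linear form $\Phi$ on $A(F')\otimes B(F)$. The number defined using $F$ is $\Phi$ of the left side of \eqref{eq:omega}, and the number defined using $F'$ is $\Phi$ of the right side. So they are equal.

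\emph{Proof of (1).} Let $\xi_\lambda=(\varphi_\lambda)_*\xi$ for an isotopy $\varphi_\lambda$. Fix $\lambda_0$, and choose tori $F_i$ for $\xi_{\lambda_0}$. For $\lambda$ near $\lambda_0$, the diffeomorphism $\psi=\varphi_\lambda\varphi_{\lambda_0}^{-1}$ is close to the identity, so the tori $\psi(F_i)$ are graphs, and they are convex for $\xi_\lambda$.

Extend the germ of $\psi$ along $F_i$ to a compactly supported diffeomorphism of $T^2\times\RR$ close to the identity. It carries ends at $F_i$ to ends at $\psi(F_i)$, preserving the pairing, and hence takes $\omega_{F_i}$ to $\omega_{\psi(F_i)}$. Together with $\psi$, these extensions give isotopies between the corresponding structures on $\widehat Y$. So $I_f(\xi_\lambda)=I_f(\xi_{\lambda_0})$. Being locally constant in $\lambda$, the number is constant.

\emph{Proof of (2).} An embedded disk can be moved into the interior of $Y_0$ by a smooth isotopy. So by (1), we may assume that $Y_0$ contains an overtwisted disk. Then $f$ vanishes for every choice of ends.

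\emph{Proof of (3).} Consider one of the neighborhoods, on which $\xi=\zeta_h$, and extend $h$ as in the definition of $\widehat\xi$. Choose a level $z_0\in(-1,1)$ whose leaves are closed, and let $S^1$ act along these leaves. Choose also a level $z_1\in(-1,z_0)$ whose leaves are closed and meet every orbit once; such levels accumulate at $z_0$.

In the quotient cylinder, $z=z_0$ is a dividing circle. Take a graph very close to this circle, lying above $z_1$ and crossing the circle transversely in two points. Its preimage $F$ is a convex torus with two dividing curves. The graph cuts the circle into an arc $\gamma^-$ below it and an arc $\gamma^+$ above it.

There are two $1$-diagrams. The restrictions $a_0$ and $\beta_0$ of $\zeta_h$ are ends at $F$ with the diagrams $\gamma^-$ and $\gamma^+$, and $\langle a_0,\beta_0\rangle=1$. Let $a_1$ and $\beta_1$ be invariant ends with the other diagram on each side. The arc of $\beta_1$ forms a contractible circle with $\gamma^-$, and the arc of $a_1$ forms one with $\gamma^+$. Therefore
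\[\omega_F=a_0\otimes\beta_0+\langle a_1,\beta_1\rangle^{-1}\,a_1\otimes\beta_1 .\]
If $\beta_1$ is attached, the upper cylinder is invariant, and its dividing set has a contractible circle above the level $z_1$. Apply (OT) to a section running from a leaf at $z_1$ to a parallel leaf far out. It shows that the resulting structure on $\widehat Y$ is overtwisted. Hence only the term with $a_0\otimes\beta_0$ at every torus contributes, and it equals $f(\widehat\xi)$.
\endproof

\proof[Proof of Theorem \ref{thm:glue}]
Take all $t_i=1$, and let $f$ be $1$ on tight classes and $0$ on overtwisted ones. If $\xi$ is stable, then $I_f(\xi)=f(\widehat\xi)=1$, so $\xi$ is tight by Proposition \ref{prop:invariant}. The completion of $\xi[k]$ is a shift of $\widehat\xi$, so $\xi[k]$ is tight as well.

If $\xi$ is not stable, an overtwisted disk lies in a compact part of $\widehat Y$. This part embeds in $(Y,\xi[k])$ when all $k_i$ are large.
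\endproof

\proof[Proof of Theorem \ref{thm:unique}]
Clearly (c) implies (b). Assume (b). Since $D(\xi[k])=\sigma^kD(\xi)$ and $\xi[k]$ is stable, it suffices to prove (a) when $\xi$ and $\xi'$ are isotopic.

Let $H\subset\ZZ^{2r}$ be the stabilizer of $\widehat\xi$, and let $\chi$ be a unitary character of $\ZZ^r/s(H)$. Define
\[f(g\cdot\widehat\xi)=\chi(s(g))\quad\text{for }g\in\ZZ^{2r},\]
and $f=0$ outside the orbit of $\widehat\xi$. This function is well-defined. It satisfies the hypotheses of Proposition \ref{prop:invariant} with $t_i=\chi(e_i)$, because the orbit consists of tight classes. Hence
\[f(\widehat{\xi'})=I_f(\xi')=I_f(\xi)=f(\widehat\xi)=1.\]
So $\widehat{\xi'}=g\cdot\widehat\xi$ for some $g$, and $\chi(s(g))=1$ for every $\chi$. Unitary characters separate the elements of $\ZZ^r/s(H)$, so $s(g)\in s(H)$. After changing $g$ by an element of $H$, it lies in the kernel of $s$. This is (a).

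Assume (a). With suitable choices of the functions $h$, the completions $\widehat\xi$ and $\widehat{\xi'}$ are isotopic. Cut the $i^\text{th}$ upper cylinder at $z=2\pi m_i^+$ and the $i^\text{th}$ lower cylinder at $z=-2\pi m_i^-$, where the $m_i^\pm$ are any integers so large that the cuts lie beyond the support of the isotopy. Gluing the resulting tori in pairs turns the two completions into $\xi[m^++m^-]$ and $\xi'[m^++m^-]$, and the isotopy descends. This proves (c).

Finally, the same cutting and gluing turns any $P\in\mathcal C(\widehat Y)$ into a structure $\xi$ on $Y$ such that $D(\xi)$ is the class of $\sigma^{m^++m^-}P$.
\endproof

\begin{lem}\label{lem:list}
On a closed irreducible $3$-manifold $Y$ there are finitely many pairs $(\eta,\TT)$, with $\TT$ pre-Lagrangian for $\eta$, such that every tight structure of finite Giroux torsion is contactomorphic to some $\eta[k]$.

If $Y=M_1\cup_TM_2$ is as in Theorem \ref{thm:count}, there are finitely many structures $\eta$ adapted to $T$ such that every tight structure of torsion $n$, with $1\leq n<\infty$, is isotopic to some $\eta[n-1]$.
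\end{lem}
\proof
Let $\xi$ be tight with finite torsion. Disjoint parallel layers can be merged: by (H2), a product region containing them contains a single layer whose length is the sum of their lengths. The number of pairwise non-parallel layers in a disjoint family is bounded by a constant $r_0$ depending only on $Y$. So there is a family of disjoint layers, of integer lengths $k_i\geq1$, whose total length is maximal. We may take its members pairwise non-parallel. The family may be empty.

After a diffeomorphism, the cores of the layers form one of finitely many systems $\TT$ (Subsection \ref{ss:finite}), on which we fix coordinates once and for all. The $i^\text{th}$ layer contains a layer of length $k_i-1$ which, in the fixed coordinates, begins and ends with the germ of $\zeta$ at $z=0$. Deleting these shorter layers, we write $\xi=\eta[k_1-1,\dots,k_r-1]$.

The manifold $(Y,\eta)$ cut along $\TT$ embeds in $(Y,\xi)$, so it is tight, and its germ along the boundary is fixed. A layer in its interior is disjoint from the deleted layers, so by maximality its length is at most $r\leq r_0$. Theorem \ref{thm:CGH} now leaves finitely many possibilities for $\eta$, which proves the first statement.

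In the second case every incompressible torus is isotopic to $T$. So the family is a single layer of length $n$, and an isotopy brings its core to $T$. It remains to see that the finite list of structures on $M_1\sqcup M_2$ is finite up to isotopy.

Since $M_i$ is hyperbolic, the Dehn twists along a boundary-parallel torus generate a subgroup of finite index in its mapping class group relative to the boundary \cite{J}. These twists can be supported in a collar on which the structure is $\zeta_h$. There they only add a compactly supported term $w(z)\,dz$ to the contact form. All the forms $\cos h\,dx-\sin h\,dy+w(z)\,dz$ are contact, so by Gray's theorem the twists do not change the isotopy class.
\endproof

\proof[Proof of Theorem \ref{thm:families}]
By Lemma \ref{lem:list}, it suffices to show that for each pair $(\eta,\TT)$, the tight structures among the $\eta[k]$ form finitely many families of the required kind. We argue by induction on the number $r$ of tori. If $r=0$, we keep $\eta$ when it is tight and discard it otherwise.

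If $\eta$ is stable along $\TT$, then all $\eta[k]$ are tight by Theorem \ref{thm:glue}, and they form one family. Otherwise there is $K$ such that $\eta[k]$ is overtwisted whenever all $k_i\geq K$. The tight ones then belong to the finitely many pairs
\[(\eta[je_i],\ \TT\setminus T_i),\qquad 1\leq i\leq r,\quad 0\leq j<K,\]
to which the induction hypothesis applies.
\endproof

\proof[Proof of Theorem \ref{thm:count}]
Let $\widehat M$ be $M$ with an upper cylinder attached. Every $P\in\mathcal C(\widehat M)$ has representatives which equal some $\zeta_h$ on the whole cylinder, with $h(z)=z$ near infinity. Let the \emph{depth} $\rho(P)\in\RR\cup\{\infty\}$ be the supremum of $-h(-1)$ over them. Then $\rho(\sigma P)=\rho(P)+2\pi$.

Define $N(M)$ as the number of $\sigma$-orbits of tight classes of finite depth. A linear change of coordinates on $\partial M$ commutes with $\sigma$ and changes depths by a bounded amount, so $N(M)$ depends only on $M$. The map $(x,y,z)\mapsto(x,-y,-z)$ preserves $\zeta$ and exchanges upper and lower cylinders. On a lower cylinder, the depth is thus the supremum of $h(1)$.

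Now let $Y=M_1\cup_TM_2$. A class $c$ on $\widehat Y$ is a pair $(P_1,P_2)$ modulo opposite shifts. Put
\[\ell(c)=\sup\{k\in\ZZ:\ \rho(P_1)+\rho(P_2)>2\pi k\},\]
so that $\ell(\sigma c)=\ell(c)+1$. For every $n\in\ZZ$, each pair of orbits of finite depth gives exactly one class with $\ell(c)=n$. So there are $N(M_1)N(M_2)$ tight classes with $\ell(c)=n$.

We make two observations.
\begin{enumerate}[label=(\roman*)]
\item \emph{If $\ell(c)\geq k\geq0$, then $c=D(\eta[k])$ for an adapted $\eta$.} Indeed, choose representatives of $P_1$ and $P_2$ whose functions satisfy $h_2(1)-h_1(-1)>2\pi k$. Join $M_1$ to $M_2$ by $\zeta_h$, where $h$ agrees with $h_1$ near $-1$ and with $h_2$ near $1$.
\item \emph{A stable $\xi$ has torsion at most $\ell(D(\xi))$.} Indeed, a layer of length $k\geq1$ is parallel to $T$ and extends slightly. So $\xi$ is isotopic to an adapted $\xi'$ with $h(1)-h(-1)>2\pi k$, and $D(\xi')=D(\xi)$ by Theorem \ref{thm:unique}.
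\end{enumerate}

Consider the finite list in the second part of Lemma \ref{lem:list}, and let $n$ be large. We determine which $\eta[n-1]$ are tight of torsion $n$. If $\eta$ is not stable, then $\eta[n-1]$ is overtwisted. If $\eta$ is stable and $\ell(D(\eta))\leq0$, then $\eta[n-1]$ has torsion less than $n$, by (ii). If $\eta$ is stable and $\ell(D(\eta))\geq2$, then $D(\eta)=D(\eta'[2])$ for some $\eta'$, by (i). In that case Theorem \ref{thm:unique} shows that $\eta[n-1]$ is isotopic to $\eta'[n+1]$, which has torsion more than $n$.

Hence every tight structure of torsion $n$ is isotopic to $\eta[n-1]$ for a stable $\eta$ on the list with $\ell(D(\eta))=1$. By Theorem \ref{thm:unique}, $D$ is then a well-defined map
\[\{\text{isotopy classes of tight structures of torsion }n\}\longrightarrow\{\text{tight }c:\ \ell(c)=n\}.\]
It is injective for large $n$: the list is finite, and two of its members with the same class become isotopic after sufficiently many Lutz twists. It is also surjective. By (i), a tight class with $\ell(c)=n$ equals $D(\eta[n])$ for some $\eta$. The structure $\eta[n]$ is tight by Theorem \ref{thm:glue}, and its torsion is exactly $n$ by (ii).

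This proves the formula. Applying it with $M_1=M_2=M$, and using that the list is finite, we see that $N(M)$ is finite.
\endproof

\end{document}
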